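\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs}
\def\noi{\noindent}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\reg{{\rm reg}}
\def\e{{\bf e}}
\def\F{\mathscr F}
\def\wM{\widetilde M}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Finite reflection groups: centralizers of involutions}
\centerline{\bf and asphericity of fixed subspaces}

\bigskip
\noi{\bf Introduction.}

Let $u$ be an involution of a finite Coxeter group $G$, with eigenspaces $V_u^+$ and $V_u^-$. Serre [Se 23] proves, one type at a time, that its centralizer $G_u$ is generated by involutions of degree 1 and 2. He deduces that $G_u$ acts as a reflection group on both eigenspaces, and asks for a direct proof. After complexification, the two eigenspaces and the real subspace $V_u^+\oplus iV_u^-$ become objects of one kind: each is the fixed space of a linear or antilinear map normalizing $G$.

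We study all such fixed spaces, for all finite complex reflection groups. The main result (th.1.1) is that, once the mirrors not containing such a space are removed from it, every remaining component is a $K(\pi,1)$. In particular, {\it every restriction of a complex reflection arrangement is a $K(\pi,1)$}, which settles the problem of Amend, Deligne and R\"ohrle [ADR 20]. We also extend Serre's theorem to complex reflection groups without using the classification (th.1.3), and describe the corresponding centralizers in Artin groups (th.1.4).

\bigskip
\noi{\bf 1. First statements.}

Let $V$ be a complex vector space of dimension $n$, and let $W\subset{\rm GL}(V)$ be a finite group generated by complex reflections. The hyperplanes fixed by the reflections of $W$ are its {\it mirrors}. An intersection of mirrors is a {\it flat}. By [St 64], the stabilizer $W_v$ of a vector $v$ is generated by reflections, and its fixed space is the smallest flat containing $v$. The {\it degree} of an element of $W$ is the codimension of its fixed space.

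A {\it symmetry} of $W$ is a linear or antilinear bijection $V\to V$ which normalizes $W$. If $E$ is a real subspace of $V$, we write $E^\reg$ for the complement in $E$ of the mirrors which do not contain $E$. A connected space is {\it aspherical}, or a $K(\pi,1)$, if its homotopy groups $\pi_i$ vanish for $i\geqslant2$.

\medskip
\noi{\bf Theorem 1.1.} {\it Let $\Gamma$ be a finite group of symmetries of $W$, and let $E=V^\Gamma$. Every connected component of $E^\reg$ is aspherical.}

\medskip
A flat is the fixed space of a subgroup of $W$. Hence:

\medskip
\noi{\bf Corollary 1.2.} {\it For every flat $X$, the space $X^\reg$ is aspherical.}

\noi{\small[The same holds for any eigenspace of a linear symmetry $\gamma$ of finite order: take $\Gamma=\langle\zeta^{-1}\gamma\rangle$, where $\zeta$ is the eigenvalue.]}

\medskip
\noi{\it Remark.} For Coxeter groups, cor.1.2 follows from Deligne's theorem on simplicial arrangements [De 72]. The case $X=V$ was completed by Bessis [Be 15], who also treats regular eigenspaces. The general statement is proposed in [ADR 20]. It is proved there for the groups $G(r,p,n)$, and eight restrictions, in three exceptional groups, are left open. When $\Gamma$ contains antilinear elements, the mirrors cut $E$ in subspaces of real codimension 1 and 2. I know of no earlier general result in that case, even for Coxeter groups.

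\medskip
\noi{\bf Theorem 1.3.} {\it Let $\tau$ be an antilinear symmetry of $W$ with $\tau^2=1$. The centralizer $W_\tau$ of $\tau$ in $W$ is generated by elements of degree $1$ and $2$.}

\medskip
Suppose now that $W=G$ is a Coxeter group, so that $V=V_\R\otimes\C$. For $u\in G$ with $u^2=1$, put
$$E_u=V_u^+\oplus iV_u^-,\qquad M_u=E_u^\reg/G_u,$$
where $V_u^\pm\subset V_\R$ are the eigenspaces of $u$. As in [Se 23], let $G_u^1$ be the subgroup of $G_u$ generated by its reflections, and let $\Gamma_u=G_u/G_u^1$. Let $A$ be the Artin group of $G$, and let $\iota$ be the automorphism of $A$ which inverts the standard generators.

\medskip
\noi{\bf Theorem 1.4.} (a) {\it The $M_u$, one for each conjugacy class of elements with $u^2=1$, are the connected components of the set of real points of $V^\reg/G$. They are aspherical.}

(b) {\it The projection $A\to G$ gives a bijection between the $A$-conjugacy classes of involutions $a\iota$ of $A\rtimes\langle\iota\rangle$ and these conjugacy classes of $G$.}

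(c) {\it If $a$ projects to $u$, the centralizer of the involution $a\iota$ in $A$ is isomorphic to $\pi_1(M_u)$. Its image in $G_u$ is a complement to $G_u^1$, hence is isomorphic to $\Gamma_u$.}

\medskip
\noi{\it Reduction of th.1.1 to irreducible groups.}

Write $V=V^W\oplus\bigoplus V_i$, where the $V_i$ correspond to the irreducible factors of $W$. The group $\Gamma$ permutes the $V_i$. Choose one index $i$ in each orbit, and let $\Gamma_i$ be its stabilizer. Then $E^\reg$ is homeomorphic to the product of a real vector space and of the spaces $(V_i^{\Gamma_i})^\reg$. So we may assume $W$ irreducible.

\smallskip
The groups generated by $n$ reflections, called {\it well-generated}, are treated together in \S\S2--5. The other types are reduced to them in \S6. Th.1.3 is proved in \S7, independently of what precedes, and th.1.4 in \S8.

\bigskip
\noi{\bf 2. The discriminant of a well-generated group.}

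In \S\S2--5, $W$ is irreducible and well-generated. Put $Q=V/W$ and $M=V^\reg/W$. Let $\wM$ be the universal covering of $M$. Its deck group $B$, acting on the left, is the braid group of $W$.

By [Be 15], th.2.4, one can choose basic invariants $f_1,\dots,f_n$ so that the reduced equation $\Delta$ of $Q\smallsetminus M$ is monic of degree $n$ in $f_n$, where $f_n$ has the largest degree $d_n$. We have $d_i<d_n$ for $i<n$: the numbers $d_n-d_i$ are the codegrees, and the codegree $0$ occurs once because $V$ is irreducible.

For $q\in Q$ and $\xi\in\C$, let $q+\xi$ be the point obtained by adding $\xi$ to the coordinate $f_n$ of $q$. Let $L(q)\in\C^n/{\rm Sym}_n$ be the multiset of roots of $\xi\mapsto\Delta(q+\xi)$. This is the extended Lyashko--Looijenga map. Let $R(q)$ be the largest modulus of an element of $L(q)$.

\medskip
\noi{\bf Monodromy.}

Put $\e(t)=e^{-2\pi it}$. The set of triples $(q,r,t)$ with $q\in Q$, $r>R(q)$ and $t\in\R$ is contractible. So the map $(q,r,t)\mapsto q+r\e(t)$ has a continuous lift $j(q,r,t)\in\wM$, which we fix. There is an element $\delta\in B$ such that
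$$j(q,r,t-1)=\delta\,j(q,r,t).$$

A {\it loop} for $q$ will be a loop $\lambda$ in $\C\smallsetminus L(q)$ based at a point $r\e(t)$ with $r>R(q)$, the real number $t$ being part of the data. The base point is allowed to slide in the contractible set of such pairs $(r,t)$. The lift of $q+\lambda$ which starts at $j(q,r,t)$ ends at $\mu_q(\lambda)j(q,r,t)$, for some $\mu_q(\lambda)\in B$. The map $\mu_q$ is a homomorphism on the free group of homotopy classes of loops. It sends a large counterclockwise circle to $\delta$. The element $\mu_q(\lambda)$ does not change under a small variation of $q$ and $\lambda$.

A {\it basis} for a multiset ${\bf x}$ is a system $(\lambda_1,\dots,\lambda_m)$ of counterclockwise lassos, one around each distinct point of ${\bf x}$, which follow arcs meeting only at the base point, and whose product is the large circle. Let $n_i$ be the multiplicity of the point encircled by $\lambda_i$.

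We shall use the following results of Bessis.

\medskip
\noi{\bf Theorem 2.1.} ([Be 15], \S5, th.7.20, \S8) {\it There are a submonoid $B^+\subset B$ and a homomorphism $\ell:B\to\Z$, with $\delta\in B^+$ and $\ell(\delta)=n$, having the following properties.}

(a) {\it The relation $a\leqslant b\Leftrightarrow a^{-1}b\in B^+$ makes $B$ a lattice, and $\delta B^+\delta^{-1}=B^+$. The monoid $B^+$ is generated by finitely many elements $a$ such that $\ell(a)=1$ and $a\leqslant\delta$.}

(b) {\it The map $L:Q\to\C^n/{\rm Sym}_n$ is proper. If $q$ is the image of $v\in V$, the multiplicity of $0$ in $L(q)$ is the codimension of the smallest flat containing $v$.}

(c) {\it Given ${\bf x}\in\C^n/{\rm Sym}_n$ and a basis for ${\bf x}$, the map $q\mapsto(\mu_q(\lambda_1),\dots,\mu_q(\lambda_m))$ is a bijection from $L^{-1}({\bf x})$ onto the set of $(s_1,\dots,s_m)$ such that}
$$s_i\in B^+,\qquad \ell(s_i)=n_i,\qquad s_1\cdots s_m=\delta.$$

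\noi{\small[Here $B^+$ is the dual braid monoid, and (a) expresses that it is a Garside monoid with group of fractions $B$. Bessis states (c) for one particular basis. Any two bases are related by Hurwitz moves. These moves preserve the factorizations of $\delta$ in $B^+$, which correspond to the factorizations of a Coxeter element that are additive for reflection length. So (c) holds for every basis. The proof of th.2.1 uses the classification.]}

\medskip
A simple counterclockwise loop is a product of members of a basis. Therefore its image by $\mu_q$ belongs to $B^+$, and has length equal to the number of points it encloses, counted with multiplicity. By (a) and (c), these images generate $B^+$ when $q$ varies.

\medskip
\noi{\bf The action of a symmetry.}

Let $\gamma$ be a symmetry of finite order. It acts on $Q$, compatibly with the grading. Since $d_i<d_n$ for $i<n$, we have
$$\gamma(q+\xi)=\gamma q+\chi(\xi),$$
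where $\chi(\xi)=c\,\xi$ if $\gamma$ is linear and $\chi(\xi)=c\,\bar\xi$ otherwise. As $\gamma$ has finite order, $|c|=1$. As $\gamma$ preserves the discriminant, $L(\gamma q)=\chi L(q)$.

Choose a map $\chi^*:t\mapsto\pm t+t_0$ such that $\chi(\e(t))=\e(\chi^*t)$. There is a unique lift $\tilde\gamma$ of $\gamma$ to $\wM$ with
$$\tilde\gamma\,j(q,r,t)=j(\gamma q,r,\chi^*t).$$
Put $\varphi(b)=\tilde\gamma b\tilde\gamma^{-1}$ for $b\in B$. By construction,
$$\mu_{\gamma q}(\chi\circ\lambda)=\varphi(\mu_q(\lambda)).\eqno(1)$$

\noi{\bf Lemma 2.2.} {\it The automorphism $\varphi$ preserves the order of $B$ if $\gamma$ is linear, and reverses it if $\gamma$ is antilinear.}

\noi{\it Proof.} The map $\chi$ takes simple loops to simple loops. It keeps their orientation in the first case and changes it in the second. By (1), $\varphi(B^+)$ is contained in $B^+$, resp. in $(B^+)^{-1}$. The same argument for $\gamma^{-1}$ gives equality.

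\bigskip
\noi{\bf 3. The metric space $\F$.}

Fix an integer $k$ with $0\leqslant k<n$. Let $z\in B$, with $\ell(z)=k$. Consider the nondecreasing maps $g:\R\to B$ which satisfy, for all $t$,
$$z\,g(t+1)=g(t)\,\delta\qquad\hbox{and}\qquad g(t)\leqslant z\,g(t).\eqno(2)$$
We have $\ell(g(t+1))-\ell(g(t))=n-k$, so $g$ is a step function with finitely many jumps in each bounded interval. We identify two such maps when they agree outside a discrete set. Each class has a unique right-continuous representative. Let $\F(z)$ be the set of classes, ordered by pointwise comparison of these representatives. Let $\F$ be the disjoint union of the $\F(z)$.

For $s\in\R$, put $g^s(t)=g(t+s)$. This shift preserves $\F(z)$ and its order, and $g\leqslant g^s$ if $s\geqslant0$. For $g,h\in\F(z)$, put
$$d(g,h)=\inf\{\,r\geqslant0:\ h\leqslant g^r\ \hbox{and}\ g\leqslant h^r\,\}.$$
Put $d=\infty$ between different sets $\F(z)$. By right-continuity, a finite infimum is attained. It follows that $d$ is a distance with values in $[0,\infty]$, and that the closed ball of centre $g$ and radius $r$ is the interval
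$$\{\,h:\ g^{-r}\leqslant h\leqslant g^r\,\}.\eqno(3)$$
Call {\it block} a class of points of $\F$ at finite distance from one another. The blocks are open. The group $B$ acts on $\F$ by isometries, $b$ sending $g\in\F(z)$ to $bg\in\F(bzb^{-1})$.

A metric space is {\it hyperconvex} if any family of closed balls, with centres $g_i$ and radii $r_i$ such that $d(g_i,g_j)\leqslant r_i+r_j$ for all $i,j$, has a common point.

\medskip
\noi{\bf Proposition 3.1.} {\it Every block is hyperconvex.}

\noi{\it Proof.} A nonempty subset of $B$ which is bounded above has a least upper bound: among the joins of its finite subsets, take one of maximal length.

Let $(h_i)$ be a nonempty family in $\F(z)$ which is bounded above. Take right-continuous representatives and put $h(t)=\bigvee_ih_i(t)$. The map $h$ is nondecreasing. Left multiplication by $z$ and right multiplication by $\delta$ are automorphisms of the ordered set $B$, so they commute with joins. Hence $h$ satisfies (2). Its class is the least upper bound of the $h_i$ in $\F(z)$.

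Suppose now that $d(g_i,g_j)\leqslant r_i+r_j$ for all $i,j$. Then $g_i^{-r_i}\leqslant g_j^{r_j}$. The least upper bound $h$ of the $g_i^{-r_i}$ therefore satisfies $g_j^{-r_j}\leqslant h\leqslant g_j^{r_j}$ for all $j$. By (3), it lies in all the balls.

\medskip
\noi{\bf Corollary 3.2.} {\it The fixed set of a finite group of isometries of a block is nonempty and contractible. In particular, the blocks are contractible, and they are the connected components of $\F$.}

\noi{\it Proof.} The hyperconvex spaces are the injective metric spaces [AP 56]. By [La 13], prop.1.2, a group of isometries of an injective space with bounded orbits has a fixed set which is nonempty and injective, hence contractible.

\medskip
\noi{\it Remark.} This way of obtaining an injective metric from a lattice with a flow is due to Haettel [Ha 24], whose construction corresponds to $z=1$. The stability of (2) under joins is a form of the convexity of summit sets in Garside theory [EM 94], and the blocks are related to Godelle's ribbons [Go 10]. The Lyashko--Looijenga map on a flat was studied, for enumerative purposes, by Douvropoulos [Do 17]. What we need in addition is that (2) describes a covering of a stratum of the discriminant. This is the subject of the next section.

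\bigskip
\noi{\bf 4. The strata $Q_k$.}

Let $Q_k$ be the set of $q\in Q$ such that $0$ has multiplicity exactly $k$ in $L(q)$. By th.2.1(b), it is the image of the $X^\reg$, for the flats $X$ of codimension $k$. On $Q_k$, the nonzero elements of $L(q)$ vary continuously.

Let $Q_k^\circ\subset Q_k$ be the set of points for which these nonzero elements all have modulus 1. It is semi-algebraic, and it is compact because $L$ is proper.

\medskip
\noi{\bf A covering of $Q_k$.}

For $q\in Q_k$, let $\varepsilon(q)$ be the smallest modulus of a nonzero element of $L(q)$. Let $P$ be the set of pairs $p=(q,\eta)$, where $q\in Q_k$ and
$$\eta:\ ]0,\varepsilon(q)[\ \times\R\longrightarrow\wM$$
is a continuous lift of $(r,t)\mapsto q+r\e(t)$. Such a lift is determined by its value at $(\varepsilon(q)/2,0)$. So $P$ is the pullback of $\wM$ by the map $q\mapsto q+\varepsilon(q)/2$, and $P\to Q_k$ is a principal $B$-covering. Let $P^\circ$ be the inverse image of $Q_k^\circ$ in $P$.

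Let $p=(q,\eta)\in P$. Define $z_p\in B$ by
$$\eta(r,t-1)=z_p\,\eta(r,t).$$
Say that $t$ is {\it free} for $q$ if the open half-line of direction $\e(t)$ does not meet $L(q)$. In that case the lift $\eta(\cdot,t)$ extends to all $r>0$. We define $g_p(t)\in B$ by
$$\eta(r,t)=g_p(t)\,j(q,r,t)\qquad(r>R(q)).$$
The element $z_p$ is a locally constant function of $p$. So is $g_p(t)$, on the open set where $t$ is free. Comparing the values at $t$ and $t+1$ gives
$$z_p\,g_p(t+1)=g_p(t)\,\delta.$$

Let $t<t'\leqslant t+1$ be free. We use two kinds of loops, both based on the half-line of parameter $t$.

(i) The loop $\lambda_t$ comes in along this half-line, turns once counterclockwise around $0$ on a small circle, and goes back.

(ii) The loop $\lambda_{t,t'}$ comes in along this half-line, follows a small circle clockwise to the parameter $t'$, goes out along the half-line of parameter $t'$, and returns along a large circle. It encloses the nonzero points of the sector counterclockwise.

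\noi Lifting them from $j(q,r,t)=g_p(t)^{-1}\eta(r,t)$, one finds
$$\mu_q(\lambda_t)=g_p(t)^{-1}z_p\,g_p(t),\qquad \mu_q(\lambda_{t,t'})=g_p(t)^{-1}g_p(t').\eqno(4)$$
Both elements belong to $B^+$. The first has length $k$. The length of the second is the number of points in the sector. Hence $g_p$ is nondecreasing, it jumps exactly at the values of $t$ which are not free, and it defines an element of $\F(z_p)$. We obtain a $B$-equivariant map
$$\Phi:P\longrightarrow\F,\qquad p\mapsto g_p.$$

\noi{\bf Proposition 4.1.} {\it The map $\Phi$ induces a homeomorphism $P^\circ\to\F$.}

\noi{\it Proof.} {\it Bijectivity.} Let $g\in\F(z)$. Let ${\bf x}$ be the multiset made of $0$, with multiplicity $k$, and of the points $\e(t)$ at which $g$ jumps, the multiplicity being the jump of $\ell\circ g$. It has $n$ elements. Choose $t_0<t_1<\dots<t_m=t_0+1$, none of them a jump, with exactly one jump between two consecutive ones. The loops
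$$\lambda_{t_0},\ \lambda_{t_0,t_1},\ \dots,\ \lambda_{t_{m-1},t_m}\eqno(5)$$
form a basis for ${\bf x}$; the first one is omitted if $k=0$. Put
$$s_0=g(t_0)^{-1}z\,g(t_0),\qquad s_i=g(t_{i-1})^{-1}g(t_i)\quad(1\leqslant i\leqslant m).$$
By (2) and the monotonicity of $g$, these elements belong to $B^+$, and
$$s_0s_1\cdots s_m=g(t_0)^{-1}z\,g(t_0+1)=\delta.$$
Their lengths are the multiplicities of ${\bf x}$; in particular $s_0=1$ if $k=0$. By th.2.1(c), there is a unique $q$ with $L(q)={\bf x}$ for which $\mu_q$ takes the values $s_i$ on (5). There is a unique $p$ above $q$ with $g_p(t_0)=g(t_0)$. By (4), we have $z_p=z$ and $g_p=g$ on $[t_0,t_0+1]$, hence everywhere by (2). Conversely, (4) shows that a preimage of $g$ in $P^\circ$ must be this point.

{\it Continuity.} Let $p\in P$ and $r>0$. Choose a finite set $T$ of free values such that $T+\Z$ meets every interval of length $r$. For $p'$ close to $p$, these values remain free, $z_{p'}=z_p$, and $g_{p'}=g_p$ on $T$, hence on $T+\Z$. Both maps being nondecreasing, $d(g_p,g_{p'})\leqslant r$.

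{\it Continuity of the inverse.} Let $p_\nu,p\in P^\circ$ be such that $\Phi(p_\nu)\to\Phi(p)$. It is enough to find a subsequence of $(p_\nu)$ tending to $p$. By compactness, we may assume that the images $q_\nu\in Q_k^\circ$ tend to a point $q'$. Choose $t$ free both for $q'$ and for the image of $p$. Since $g_p$ is constant near $t$, we have $g_{p_\nu}(t)=g_p(t)$ for large $\nu$. Let $p'$ be the point above $q'$ with $g_{p'}(t)=g_p(t)$. The value at $t$ is constant along the local section through $p'$, and it distinguishes the points of a fibre. So $p_\nu$ lies on this section for large $\nu$, and $p_\nu\to p'$. Then $\Phi(p')=\Phi(p)$, whence $p'=p$.

\medskip
We transport the distance $d$ to $P^\circ$ by means of $\Phi$.

\medskip
\noi{\bf Proposition 4.2.} {\it Let $\gamma$ be a symmetry of finite order. Its action on $Q_k^\circ$ lifts to an isometry of $P^\circ$.}

\noi{\it Proof.} With the notation of \S2, send $p=(q,\eta)$ to $\gamma p=(\gamma q,\eta')$, where $\eta'(r,\chi^*t)=\tilde\gamma\,\eta(r,t)$. This is a lift of $\gamma$, and
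$$z_{\gamma p}=\varphi(z_p)^{\pm1},\qquad g_{\gamma p}(\chi^*t)=\varphi(g_p(t)).$$
By lemma 2.2, the maps $\chi^*$ and $\varphi$ either both preserve the order or both reverse it. In each case the condition
$$g(t-r)\leqslant h(t)\leqslant g(t+r)\quad\hbox{for all $t$ outside a discrete set}$$
holds for $(g_p,g_{p'})$ if and only if it holds for $(g_{\gamma p},g_{\gamma p'})$. By (3), $d$ is preserved.

\medskip
\noi{\bf Proposition 4.3.} {\it There is a deformation retraction of $Q_k$ onto $Q_k^\circ$ which commutes with all the symmetries of finite order.}

\noi{\it Proof.} For $0\leqslant s\leqslant1$, put $\rho_s(\xi)=|\xi|^{s-1}\xi$ if $\xi\neq0$, and $\rho_s(0)=0$. Let $q\in Q_k$.

If $s>0$, the map $\rho_s$ is an orientation-preserving homeomorphism of $\C$, so it takes bases to bases. By th.2.1(c), there is a unique point $H_sq$ with
$$L(H_sq)=\rho_sL(q),\qquad \mu_{H_sq}(\rho_s\circ\lambda)=\mu_q(\lambda)\quad\hbox{for every loop }\lambda.$$
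For $s=0$, choose $p$ above $q$, and let $H_0q$ be the image in $Q_k^\circ$ of the point of $P^\circ$ having the same image as $p$ under $\Phi$. This does not depend on $p$, and $L(H_0q)=\rho_0L(q)$.

For every $s\in[0,1]$, the points $q$ and $H_sq$ have the same free values, and the same monodromy on the loops $\lambda_t$ and $\lambda_{t,t'}$. This follows from (4) if $s=0$, and from the fact that $\rho_s$ preserves half-lines if $s>0$. Since the loops (5) form a basis, $H_s$ is the identity on $Q_k^\circ$. Also $H_1$ is the identity on $Q_k$. As $\rho_s$ commutes with $\chi$, formula (1) shows that $H_s$ commutes with the symmetries.

It remains to prove continuity. Let $(s_\nu,q_\nu)\to(s,q)$, and put $q'_\nu=H_{s_\nu}q_\nu$. We have $L(q'_\nu)\to\rho_sL(q)$. Since $L$ is proper, we may assume that $q'_\nu\to q'$, and we must show that $q'=H_sq$. If $s>0$, then for each loop $\lambda$ and for large $\nu$,
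$$\mu_{q'}(\rho_s\circ\lambda)=\mu_{q'_\nu}(\rho_{s_\nu}\circ\lambda)=\mu_{q_\nu}(\lambda)=\mu_q(\lambda).$$
If $s=0$, take a basis of the form (5) for $L(q')$. For large $\nu$, the monodromies of $q'$, $q'_\nu$, $q_\nu$ and $q$ agree on the loops of types (i) and (ii) having these parameters. In both cases th.2.1(c) gives $q'=H_sq$.

\bigskip
\noi{\bf 5. Well-generated groups.}

Let $\Gamma$ be a finite group of symmetries. We need the following standard fact.

\medskip
\noi{\bf Lemma 5.1.} {\it Let $Y'\to Y$ be a $\Gamma$-equivariant covering, with $Y^\Gamma$ locally connected. Each component of $(Y')^\Gamma$ is a covering of a component of $Y^\Gamma$.}

\noi{\it Proof.} Above $Y^\Gamma$, the elements of $\Gamma$ act as deck transformations. The fixed set of a deck transformation is open and closed.

\medskip
The spaces $Y^\Gamma$ to which we apply this are semi-algebraic, hence locally connected.

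\medskip
\noi{\bf Proposition 5.2.} {\it The components of $Q_k^\Gamma$ are aspherical.}

\noi{\it Proof.} By prop.4.3, we may replace $Q_k$ by $Q_k^\circ$. Let $q\in(Q_k^\circ)^\Gamma$, let $p\in P^\circ$ lie above $q$, and let $Y'$ be the component of $p$ in $P^\circ$. By prop.4.1 and cor.3.2, $Y'$ is a block.

For $\gamma\in\Gamma$, compose the lift of prop.4.2 with the element of $B$ which makes it fix $p$. The result is an isometry of $Y'$. A lift to the connected space $Y'$ is determined by its value at $p$, so these isometries define an action of $\Gamma$ on $Y'$. By cor.3.2, $(Y')^\Gamma$ is contractible. By lemma 5.1, it is a covering of the component of $q$ in $(Q_k^\circ)^\Gamma$. This component is therefore aspherical.

\medskip
\noi{\bf Corollary 5.3.} {\it Th.1.1 holds for irreducible well-generated groups.}

\noi{\it Proof.} We may assume $E\neq0$. Let $X$ be the smallest flat containing $E$, and let $k<n$ be its codimension. The flat $X$ is stable under $\Gamma$, and $E^\reg=(X^\reg)^\Gamma$. Let $N$ be the stabilizer of $X$ in $W$. An element of $W$ which fixes a point of $X^\reg$ fixes $X$. Hence $X^\reg\to X^\reg/N$ is a covering. Moreover $X^\reg$ is open and closed in the inverse image of $Q_k$ in $V$, so $X^\reg/N$ is a component of $Q_k$. Lemma 5.1 and prop.5.2 now apply.

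\medskip
\noi{\it Remark.} Since the components of $P$ are simply connected, $\pi_1(X^\reg/N)$ embeds in $B$, as the stabilizer of a block. It acts freely, properly and cocompactly on this injective metric space.

\medskip
For $k=0$ one can say more. Let $\widetilde\Gamma$ be the group of pairs formed by an element of $\Gamma$ and a lift to $\wM$ of its action on $M$. It is an extension of $\Gamma$ by $B$.

\medskip
\noi{\bf Proposition 5.4.} {\it If $\sigma:\Gamma\to\widetilde\Gamma$ is a section, $\wM^{\sigma(\Gamma)}$ is nonempty and contractible. Its image in $M$ is a component of $M^\Gamma$, whose fundamental group is the centralizer of $\sigma(\Gamma)$ in $B$. This gives a bijection between the $B$-conjugacy classes of sections and the components of $M^\Gamma$.}

\noi{\it Proof.} For $k=0$ we have $Q_0=M$, and $P$ is identified with $\wM$ by $\eta\mapsto\lim_{r\to0}\eta(r,t)$. The deformation of prop.4.3 lifts to a $\widetilde\Gamma$-equivariant deformation retraction of $\wM$ onto $P^\circ$. So $P^\circ$ is a single block. The group $\widetilde\Gamma$ acts on it by isometries, by prop.4.2. Cor.3.2 gives the first assertion.

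A point of $\wM$ above $M^\Gamma$ is fixed by exactly one section. Thus the sets $\wM^{\sigma(\Gamma)}$ are the components of the inverse image of $M^\Gamma$. The group $B$ permutes them as it permutes the sections by conjugation. The other assertions follow.

\bigskip
\noi{\bf 6. The other types.}

An irreducible group which is not well-generated has rank 2, or is of type $G(de,e,n)$ with $d,e\geqslant2$, or is of type $G_{31}$; see [Be 15], \S2.

\medskip
\noi{\bf Rank 2.}

The space $E$ is a complex subspace of $V$ or a real form of one. So either $\dim_\R E\leqslant2$, and $E^\reg$ is an open subset of $\R^m$ with $m\leqslant2$, or $E=V$, and $E^\reg$ is the product of $\C^\times$ and a punctured affine line. In both cases the components are aspherical.

\medskip
\noi{\bf Type $G(de,e,n)$, with $d\geqslant2$ and $n\geqslant3$.}

Put $m=de$. The mirrors are the hyperplanes $x_i=0$ and $x_i=\zeta x_j$, where $\zeta^m=1$. They are also those of the well-generated group $W'=G(m,1,n)$. It is enough to check that $\Gamma$ normalizes $W'$.

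The invariant hermitian norm of $W$ is unique up to a scalar, so the finite group $\Gamma$ preserves it. Let $r$ be a unitary reflection which fixes a mirror and permutes the mirrors. If it fixes $x_1=0$, its eigenvalue is an $m$-th root of unity. If it fixes $x_1=\zeta x_2$, it permutes the three mirrors through the flat $x_1=\zeta x_2,\ x_2=x_3$. Then $r^2$ stabilizes each of the three, so it acts as a scalar on the normal plane, and $r^2=1$. Thus $W'$ is the group generated by all such reflections $r$. This description is invariant under $\Gamma$.

\medskip
\noi{\bf Type $G_{31}$.}

Let $W_8$ be the Weyl group of type $E_8$, acting on its complexified representation $V_8$, and let $w$ be a regular element of order 4. We may take for $V$ the $i$-eigenspace of $w$, and for $W$ the centralizer of $w$ [Sp 74]. The mirrors of $W$ are the intersections of $V$ with those of $W_8$ [DL 95]. The normalizer of $W$ in ${\rm GL}(V)$ is $\C^\times W$ ([BMM 99], 3.13).

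Let $\mathscr N$ be the stabilizer of $V$ in the group generated by $W_8$, by the scalars of modulus 1, and by complex conjugation. Since $w$ is conjugate to $w^{-1}$ in $W_8$, the group $\mathscr N$ contains an antilinear element which induces a symmetry of $W$. It follows that every symmetry of $W$ of finite order is the restriction of an element of $\mathscr N$.

The kernel of the restriction to $V$ is finite, and it contains $i^{-1}w$, whose fixed space is $V$. Hence the inverse image $\Gamma_8$ of $\Gamma$ in $\mathscr N$ is a finite group of symmetries of $W_8$, and $V_8^{\Gamma_8}=E$. The set $E^\reg$ is the same for $W$ and for $W_8$. Cor.5.3, applied to $W_8$, completes the proof of th.1.1.

\bigskip
\noi{\bf 7. The centralizer of an antilinear involution.}

Here $W$ is arbitrary, $\tau$ is as in th.1.3, and $E=V^\tau$. Since $V=E\otimes\C$, the degree of an element of $W_\tau$ is also the real codimension of its fixed space in $E$.

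Let $\pi:V\to Q=V/W$ be the projection; it is proper. The algebra of invariants is a polynomial algebra, stable under $f\mapsto\overline{f\circ\tau}$. It has a system of basic invariants fixed by this involution, which identifies $Q^\tau$ with $\R^n$. Let $Z_i$ be the union of the flats of codimension $\geqslant i$. The sets $Z_i\cap E$ and $\pi(Z_i)\cap Q^\tau$ are real algebraic, of dimension $\leqslant n-i$.

\medskip
\noi{\bf Lemma 7.1.} {\it Suppose that $W_\tau$ has no element of degree $1$. Then $\pi(E)=Q^\tau$, and every involution of the coset $W\tau$ is $W$-conjugate to $\tau$.}

\noi{\it Proof.} The set $\Omega=Q^\tau\smallsetminus\pi(Z_2)$ is connected and dense in $Q^\tau$. Its intersection with $\pi(E)$ is nonempty and closed in $\Omega$. Let us show that it is open.

If $v\in E\smallsetminus Z_2$, the group $W_v$ is trivial or is generated by one reflection. Its order $m$ is odd, since otherwise its element of order 2 would commute with $\tau$. In suitable local coordinates compatible with $\tau$, the map $\pi$ is given near $v$ by $(x_1,x_2,\dots,x_n)\mapsto(x_1^m,x_2,\dots,x_n)$. As $m$ is odd, this is an open map on real points. Hence $\pi(E)$ contains $\Omega$. Being closed, it is equal to $Q^\tau$.

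Let $\tau'\in W\tau$ be an involution. The real form $V^{\tau'}$ contains a vector $v$ with $W_v=1$. We have $\pi(v)\in Q^\tau$, so $wv\in E$ for some $w\in W$. The maps $\tau'$ and $w^{-1}\tau w$ both fix $v$, and differ by an element of $W$. They are therefore equal.

\medskip
Return to the general case. Let $W_\tau^1$ be the subgroup of $W_\tau$ generated by its elements of degree 1. It is a real reflection group on $E$, normal in $W_\tau$. Let $C\subset E$ be one of its open chambers, and let $K$ be the stabilizer of $C$ in $W_\tau$. Then $W_\tau=W_\tau^1\rtimes K$.

\medskip
\noi{\bf Proposition 7.2.} {\it The map $\pi$ induces a homeomorphism from $C/K$ onto an open subset of $Q^\tau$.}

\noi{\it Proof.} Let $v\in C$. The reflection group $W_v$ is normalized by $\tau$, and none of its elements of degree 1 commutes with $\tau$. So lemma 7.1 applies to $W_v$.

Suppose that $wv\in C$, with $w\in W$. The involution $w^{-1}\tau w$ fixes $v$, so it belongs to $W_v\tau$. Hence it is equal to $y^{-1}\tau y$ for some $y\in W_v$. The element $wy^{-1}$ commutes with $\tau$ and sends $v$ to $wv$, so it belongs to $K$. This proves injectivity.

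Factor $\pi$ as $V\to V/W_v\to Q$, and let $v'$ be the image of $v$ in $V/W_v$. The second map is a local isomorphism at $v'$, compatible with $\tau$. The first is proper, maps $E$ onto $(V/W_v)^\tau$, and has $v$ as its only point above $v'$. So the image of a neighbourhood of $v$ in $E$ is a neighbourhood of $\pi(v)$ in $Q^\tau$. This proves openness.

\medskip
\noi{\it Proof of th.1.3.} The finite group $K$ fixes a point of the convex set $C$. Hence $C/K$ is contractible. By prop.7.2, $\pi(C)$ is thus a contractible open subset of $\R^n$.

Put $C'=C\smallsetminus Z_3$. This set is connected. The quotient $C'/K=\pi(C)\smallsetminus\pi(Z_3)$ is simply connected, since it is obtained from a simply connected manifold by removing a closed semi-algebraic set of codimension $\geqslant3$.

Let $K'$ be the subgroup of $K$ generated by the elements which fix a point of $C'$. It is normal, and $K/K'$ acts freely on the connected space $C'/K'$, with quotient $C'/K$. So $K'=K$. An element which fixes a point outside $Z_3$ has degree $\leqslant2$. Since $W_\tau=W_\tau^1\rtimes K$, the theorem follows.

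\medskip
\noi{\it Remark.} The generators of degree 2 cannot always be taken to be involutions. If $W=\mu_m\times\mu_m$ acts diagonally on $\C^2$, and $\tau(x,y)=(\bar y,\bar x)$, then $W_\tau$ is cyclic of order $m$.

\bigskip
\noi{\bf 8. Coxeter groups.}

Let $G$ be a finite Coxeter group, and let $u\in G$, with $u^2=1$. Apply \S7 to $\tau(v)=u\bar v$. We have
$$E=E_u,\qquad W_\tau=G_u,\qquad W_\tau^1=G_u^1,\qquad K\simeq\Gamma_u.$$

\noi{\bf Serre's theorem.}

We saw that $K$ is generated by elements $w\neq1$ which fix a point $v\in C\smallsetminus Z_3$. The stabilizer of $v$ is normalized by $u$, and none of its reflections commutes with $u$. It therefore has rank 2. On the real plane spanned by its roots, $u$ does not act by $\pm1$, so it acts as a reflection. The element $w$ commutes with this reflection and fixes the orthogonal complement of the plane. Hence $w^2=1$.

Thus $G_u$ is generated by involutions of degree 1 and 2. This is th.1.1 of [Se 23], now obtained without the classification. Th.2.9 of [Se 23] is deduced from it there by a uniform argument.

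\medskip
\noi{\it Remark.} A proof of this kind is asked for in [Se 23], and again in [DPR 25]. For Weyl groups, a uniform algebraic argument can also be drawn from Vogan's description of the centralizer ([Vo 82], prop.3.12). The sets $\pi(C)$ appear, for simple singularities, in Looijenga's work on the real discriminant [Lo 78].

\medskip
\noi{\bf Proof of th.1.4.}

Everything is compatible with products, so we may assume $G$ irreducible. It is then well-generated. Put $M=V^\reg/G$, and let $\Gamma$ be generated by complex conjugation.

(a) If $v\in V^\reg$ has a real image in $M$, there is a unique $u\in G$ with $u\bar v=v$. We have $u^2=1$ and $v\in E_u$. The element $u$ is a locally constant function of $v$, and replacing $v$ by $gv$ replaces it by $gug^{-1}$. So $M^\Gamma$ is the disjoint union of the open subsets $M_u$.

Write a linear form defining a mirror as $\alpha^++\alpha^-$, according to the decomposition $V_\R=V_u^+\oplus V_u^-$. On $E_u$ its real part is given by $\alpha^+$ and its imaginary part by $\alpha^-$. The mirror therefore cuts $E_u$ in codimension 1 if the corresponding reflection commutes with $u$, and in codimension 2 otherwise. Hence the components of $E_u^\reg$ are the sets $C\cap V^\reg$, where $C$ runs through the chambers of $G_u^1$. These are permuted transitively by $G_u$. So $M_u=(C\cap V^\reg)/K$ is connected. It is aspherical by prop.5.2.

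(b) By [Br 71], $B=A$, the base point being taken in a real chamber. The standard generators are represented by half-turns around the walls of this chamber, and complex conjugation inverts them. So $\widetilde\Gamma=A\rtimes\langle\iota\rangle$, and the sections of $\widetilde\Gamma\to\Gamma$ are given by the involutions $a\iota$.

The map $\wM\to V^\reg$ carries the action of $a\iota$ to $v\mapsto u\bar v$, where $u$ is the image of $a$. The fixed set of $a\iota$ thus lies above $E_u^\reg$, and its image in $M$ is $M_u$. Now (b) follows from (a) and prop.5.4.

(c) The first assertion is contained in prop.5.4. The fixed set of $a\iota$ covers one component $C\cap V^\reg$ of $E_u^\reg$. The image in $G$ of the centralizer of $a\iota$ is then the group $K$ of the covering $C\cap V^\reg\to M_u$. It is a complement to $G_u^1$.

\medskip
\noi{\it Example.} Take $G={\rm Sym}_N$, and let $u$ be a product of $d$ disjoint transpositions. Then $M_u$ is a space of monic real polynomials with simple roots, of which $d$ lie in the upper half-plane. Its fundamental group is the braid group on $d$ strands. The map to $\Gamma_u={\rm Sym}_d$ is the usual one.

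\bigskip
\begin{center}{\sc References}\end{center}

\noi[ADR 20] N. Amend, P. Deligne \& G. R\"ohrle, {\it On the $K(\pi,1)$-problem for restrictions of complex reflection arrangements}, Compositio Math. {\bf156} (2020), 526--532.

\noi[AP 56] N. Aronszajn \& P. Panitchpakdi, {\it Extension of uniformly continuous transformations and hyperconvex metric spaces}, Pacific J. Math. {\bf6} (1956), 405--439.

\noi[Be 15] D. Bessis, {\it Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. {\bf181} (2015), 809--904.

\noi[BMM 99] M. Brou\'e, G. Malle \& J. Michel, {\it Towards spetses I}, Transform. Groups {\bf4} (1999), 157--218.

\noi[Br 71] E. Brieskorn, {\it Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent. Math. {\bf12} (1971), 57--61.

\noi[De 72] P. Deligne, {\it Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. {\bf17} (1972), 273--302.

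\noi[DL 95] J. Denef \& F. Loeser, {\it Regular elements and monodromy of discriminants of finite reflection groups}, Indag. Math. {\bf6} (1995), 129--143.

\noi[Do 17] T. Douvropoulos, {\it Applications of geometric techniques in Coxeter--Catalan combinatorics}, thesis, University of Minnesota, 2017.

\noi[DPR 25] J.M. Douglass, G. Pfeiffer \& G. R\"ohrle, {\it Parabolic normalizers in finite Coxeter groups as subdirect products}, arXiv:2509.15850.

\noi[EM 94] E.A. Elrifai \& H.R. Morton, {\it Algorithms for positive braids}, Quart. J. Math. {\bf45} (1994), 479--497.

\noi[Go 10] E. Godelle, {\it Parabolic subgroups of Garside groups II: ribbons}, J. Pure Appl. Algebra {\bf214} (2010), 2044--2062.

\noi[Ha 24] T. Haettel, {\it Lattices, injective metrics and the $K(\pi,1)$ conjecture}, Algebr. Geom. Topol. {\bf24} (2024), 4007--4060.

\noi[La 13] U. Lang, {\it Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. {\bf5} (2013), 297--331.

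\noi[Lo 78] E. Looijenga, {\it The discriminant of a real simple singularity}, Compositio Math. {\bf37} (1978), 51--62.

\noi[Se 23] J-P. Serre, {\it Groupes de Coxeter finis : centralisateurs d'involutions}, Springer LNM {\bf2313} (2023), 279--300; arXiv:2203.09979.

\noi[Sp 74] T.A. Springer, {\it Regular elements of finite reflection groups}, Invent. Math. {\bf25} (1974), 159--198.

\noi[St 64] R. Steinberg, {\it Differential equations invariant under finite reflection groups}, Trans. Amer. Math. Soc. {\bf112} (1964), 392--400.

\noi[Vo 82] D.A. Vogan, {\it Irreducible characters of semisimple Lie groups IV. Character-multiplicity duality}, Duke Math. J. {\bf49} (1982), 943--1073.

\end{document}
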